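\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\git}{/\!\!/}
\newcommand{\e}{\varepsilon}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Symplectic resolutions with exceptional gauge group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which connected reductive groups can act freely on a nonempty central fibre of the moment map of a symplectic representation. For the cotangent bundle of a representation with finite generic stabilizer, we prove that the group is special, so that only factors $SL_n$ and $Sp_{2n}$ occur. This fails in general: we construct smooth hyperk\"ahler quotients of flat space by groups with a factor $G_2$ or $SO_7$. We then classify the symplectically resolvable Hamiltonian reductions of the product of the nilpotent cone of a simple group with a large multiple of a representation. Four exceptional series appear. The series for $G_2$ contains infinitely many indecomposable cones that are not quiver varieties, hypertoric varieties, finite quotient singularities, Slodowy cones or affine Grassmannian slices.
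\end{abstract}

\maketitle

\section{Introduction}

Conical symplectic resolutions are central to geometric representation theory, but the supply of examples is small. The standard lists \cite{BPW,Kam} are built from Nakajima quiver varieties, hypertoric varieties, Slodowy varieties, slices in the affine Grassmannian and resolutions of finite quotient singularities. The first two families are Hamiltonian reductions of vector spaces by products of general linear groups. For other groups the usual obstacle is the presence of stabilizers, and the general results are negative. For instance, under largeness assumptions, a reduction by a connected semisimple group has no symplectic resolution \cite{BS1,FL}. In this article we study how far one can move away from general linear groups, and we obtain resolutions outside all five families.

Let $G$ be a connected complex reductive group, $V$ a symplectic representation and $\mu\colon V\to\g^*$ its quadratic moment map. For a character $\chi$ of $G$, we call $(G,V,\chi)$ \emph{free} if $\mu^{-1}(d\chi)$ is nonempty and $G$ acts freely on it. The quotient $\mu^{-1}(d\chi)/G$ is then a smooth hyperk\"ahler quotient of $V$. The basic question is whether an orthogonal or exceptional group can be a factor of $G$ in a free triple. It can.

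\begin{thm}\label{t:linear}
Let $H$ be $G_2$ or $SO_7$, and let $a\ge3$. There is a free triple $(G,V,\chi)$ with
\[
G=(H\times Sp_6\times SL_4\times GL_3\times GL_2\times GL_1)/\Z_2,\qquad \dim V=14a+118 .
\]
The quotient has dimension $14a-10$ for $G_2$, and $14a-24$ for $SO_7$.
\end{thm}

These representations are not of the form $N\oplus N^*$. In that more familiar setting there is an obstruction. Recall that $G$ is \emph{special} if every principal $G$-bundle is Zariski locally trivial. By \cite{Gr}, this holds if and only if $[G,G]$ is a direct product of special linear and symplectic groups.

\begin{thm}\label{t:special}
Let $N$ be a representation of $G$ containing a point with finite stabilizer. If $(G,N\oplus N^*,\chi)$ is free, then $G$ is special. Conversely, each of the groups $SL_n$ and $Sp_{2n}$ is a factor of $[G,G]$ for some free triple of this kind.
\end{thm}

The assumption on $N$ holds whenever $\mu$ is flat. The examples with a symplectic factor use representations found by Burde, Globke and Minchenko \cite{BGM}.

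\subsection{Classification of symplectic resolutions}\label{ss:class}
In Theorem \ref{t:linear}, the factors other than $H$ serve only to produce a regular semisimple adjoint orbit. It is therefore natural to work directly with the Springer resolution, of which such an orbit is a deformation.

Let $G$ now be almost simple, with Borel subgroup $B$ and nilpotent cone $\cN\subset\g^*$. Fix a faithful representation $U$ and an integer
\begin{equation}\label{e:a}
a\ge\max\{\dim U,\ \dim B+1\}.
\end{equation}
We take $V=(U\oplus U^*)^{\oplus a}$ and set
\[
Y_a(G,U):=\mu^{-1}(\cN)\git G .
\]

\begin{thm}\label{t:class}
The variety $Y_a(G,U)$ is a conical symplectic singularity of dimension $2a\dim U-2\dim B$. It admits a projective symplectic resolution if and only if every nontrivial irreducible summand of $U$ is isomorphic to $U_0$ or $U_0^*$, where $(G,U_0)$ is isomorphic to one of the following pairs:
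\begin{itemize}
\item[(i)] $(SL_n,\C^n)$, $(PGL_n,\mf{sl}_n)$, $(SO_n,\C^n)$, $(Sp_{2n},\C^{2n})$;
\item[(ii)] $(G_2,\C^7)$, $(Spin_7,\C^8)$, $(PSp_6,\Lambda^2_0\C^6)$, $(SL_6/\Z_3,\Lambda^3\C^6)$.
\end{itemize}
\end{thm}

The resolution is a Hamiltonian reduction of $T^*(G/B)\times V$. It is smooth precisely when the weights of $U$ form a unimodular system, the condition familiar from hypertoric varieties \cite{BD}. The pairs in (i) belong to the circle of constructions of Kraft--Procesi \cite{KP} and Nakajima \cite{Nak}. We know of no earlier appearance of the resolutions in (ii).

\subsection{Comparison with the known families}
By a \emph{linear reduction} we mean a reduced GIT quotient of a central fibre of the moment map of a symplectic representation of a reductive group, possibly disconnected. Quiver varieties, hypertoric varieties and finite symplectic quotient singularities are all of this form. By a \emph{Slodowy cone} we mean a connected component of the affinization of the preimage of a Slodowy slice in $T^*(H/P)$, for $H$ semisimple and $P$ parabolic.

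\begin{thm}\label{t:new}
Let $a\ge9$ and $Y=Y_a(G_2,\C^7)$, a symplectically resolvable cone of dimension $14a-16$. As a Poisson variety, $Y$ is not isomorphic to any of the following:
\begin{itemize}
\item[(a)] a product of two Poisson varieties of positive dimension;
\item[(b)] a linear reduction;
\item[(c)] a transversal slice in an affine Grassmannian;
\item[(d)] a Slodowy cone of classical type or, if $a\ge19$, of any type.
\end{itemize}
\end{thm}

\begin{remark}
We do not determine all simple factors that can occur in arbitrary free triples, nor whether the assumption on $N$ in Theorem \ref{t:special} can be dropped. We also do not compare $Y$ with general Coulomb branches.
\end{remark}

Theorems \ref{t:linear} and \ref{t:special} are proved in Section \ref{s:linear}, Theorem \ref{t:class} in Section \ref{s:springer}, and Theorem \ref{t:new} in Section \ref{s:g2}.

\subsection*{Conventions}
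We work over $\C$. An action is free if all stabilizers are trivial. The $\chi$-semistable locus of $Z$ is written $Z^\chi$. A conical symplectic singularity is a normal affine variety with symplectic singularities and a contracting $\C^\times$-action for which the symplectic form has positive weight.

\section{Linear Hamiltonian reductions}\label{s:linear}

\subsection{Stability and slices}
We need two standard facts.

\begin{lem}\label{l:rotate}
If $(G,V,\chi)$ is free, then $G$ acts freely on $\mu^{-1}(0)^\chi$.
\end{lem}

\begin{proof}
It is enough to consider closed orbits in $\mu^{-1}(0)^\chi$. Choose a maximal compact subgroup $K$ and a compatible $K$-invariant quaternionic Hermitian structure on $V$. By \cite{KN,Ki}, the closed orbits in $\mu^{-1}(0)^\chi$, and those in $\mu^{-1}(d\chi)$, correspond to the $K$-orbits in two level sets of the hyperk\"ahler moment map. Stabilizers in $G$ are the complexifications of those in $K$. Multiplication by a suitable nonzero quaternion identifies the two level sets $K$-equivariantly.
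\end{proof}

The second fact is the symplectic slice theorem \cite{Lo,Ma}, in which $G$ may be disconnected. Let $v$ be a semistable point with $\mu(v)$ central, whose orbit is closed in the semistable locus. Let $S$ be its stabilizer and $W=(\g v)^\perp/\g v$. Then, after shifting $\mu$ by $\mu(v)$, a saturated analytic neighborhood of $Gv$ is isomorphic as a Hamiltonian $G$-manifold to a neighborhood of $G/S$ in the reduction of $T^*G\times W$ by $S$. In particular, every germ of a linear reduction is Poisson isomorphic to the germ at the origin of some $(\mu_W^{-1}(0)\git S)_{\mathrm{red}}$.

\subsection{Proof of Theorem \ref{t:linear}}
The construction joins a chain of type $A$ to an orthosymplectic chain as in \cite{KP}, using the isomorphism $\mf{sl}_4\cong\mf{so}(\Lambda^2\C^4)$. Give $\Lambda^2\C^4$ and $\C^7$ their invariant symmetric forms, and give $\C^6$ and $\C^{2a}$ symplectic forms. Let $V$ be the space of tuples of linear maps
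\[
x_j\colon\C^j\to\C^{j+1},\qquad y_j\colon\C^{j+1}\to\C^j\qquad(j=1,2,3),
\]
\[
p\colon\Lambda^2\C^4\to\C^6,\qquad q\colon\C^6\to\C^7,\qquad r\colon\C^{2a}\to\C^7 .
\]
This is a symplectic representation of $H\times Sp_6\times SL_4\times GL_3\times GL_2\times GL_1$, of dimension $40+36+42+14a$. The element $z=(1,1,-1,-1,-1,-1)$ acts trivially, and $G$ is the quotient by $\langle z\rangle$. Put $(\theta_1,\theta_2,\theta_3)=(3,1,1)$ and $\chi=\prod_j\det_{GL_j}^{\theta_j}$. Note that $\chi(z)=1$.

Write $*$ for adjoints, set $x_0y_0=0$, and let $A\in\mf{so}(\Lambda^2\C^4)$ be the action of the traceless part of $x_3y_3$. With a suitable sign convention, $\mu=d\chi$ reads
\begin{equation}\label{e:moment}
y_jx_j-x_{j-1}y_{j-1}=\theta_j,\qquad p^*p=c_1A,\qquad q^*q=c_2pp^*,\qquad qq^*+c_3rr^*\in\mf h^\perp .
\end{equation}
Here the $c_i$ are nonzero constants, and $\mf h^\perp\subset\mf{so}_7$ is the orthogonal complement for the trace form.

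These equations can be solved from left to right. First take $x_j$ injective and solve for $y_j$. Every skew form on a six-dimensional space is pulled back from the symplectic space $\C^6$, which gives $p$. Every symmetric form on $\C^6$ is pulled back from $\C^7$, which gives $q$. Finally, every skew form on $\C^7$ is pulled back from $\C^{2a}$, since $a\ge3$, which gives $r$.

Now take any solution. By induction, $y_jx_j$ has the eigenvalues $\theta_i+\dots+\theta_j$ for $1\le i\le j$. So each $x_j$ is injective, and $x_3y_3$ has eigenvalues $0,1,2,5$. Hence $A$ has eigenvalues $\pm1,\pm2,\pm3$. It follows that $p$ is invertible, that $q$ is injective, and that
\begin{equation}\label{e:distinct}
D:=qq^*\in\mf{so}_7\quad\text{has rank six and seven distinct eigenvalues.}
\end{equation}
Consider an element of the product group fixing this solution, and let $h\in H$ be its first component. If $h=1$, then the injectivity of $q$, $p$ and the $x_j$ shows that the element lies in $\langle z\rangle$. So we must show that $h=1$.

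The element $h$ commutes with $D$, and is therefore semisimple. Its fixed space $F\subset\C^7$ contains the image of $r$. If $H=SO_7$, then $D=-c_3rr^*$, so $\dim F\ge6$ and $h=1$.

Let $H=G_2$ and suppose that $h\ne1$. After conjugation, $h=\mathrm{diag}(t_1,t_2,t_3)\in SL_3\subset G_2$, acting on $\C^7=\C^3\oplus\C\oplus(\C^3)^*$. At most one $t_i$ equals $1$. By \eqref{e:moment}, $D$ is orthogonal to every element of $\g_2$ that annihilates $F$.

If no $t_i$ equals $1$, then the centralizer of $h$ in $\mf{so}_7$ is $\mf{gl}_3$, and $\mf{sl}_3$ annihilates $F$. So $D$ is a scalar on $\C^3$, contradicting \eqref{e:distinct}.

If $t_3=1$, then $F^\perp=\C^2\oplus(\C^2)^*$ is preserved by $D$. The subalgebra $\mf{sl}_2\subset\mf{sl}_3$ annihilating $F$ is one of the two simple ideals of $\mf{so}(F^\perp)$. So $D|_{F^\perp}$ lies in the other ideal, whose elements have eigenvalues of the form $c,c,-c,-c$. This again contradicts \eqref{e:distinct}.

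Thus the action is free, and the quotient has dimension $\dim V-2\dim G=14a+18-2\dim H$. \qed

\subsection{Finite abelian subgroups}
The obstruction in Theorem \ref{t:special} comes from the next proposition. The use of iterated Laurent series and specialization to study finite abelian subgroups goes back to the fixed point method of Reichstein--Youssin and Koll\'ar--Szab\'o \cite{RY}.

\begin{prop}\label{p:toral}
Let $(G,N\oplus N^*,\chi)$ be free, where $N$ contains a point with finite stabilizer. Then every finite abelian subgroup $E<G$ lies in a maximal torus.
\end{prop}

\begin{proof}
Let $\cZ=\mu^{-1}(\C\, d\chi)$, a closed cone in $V=N\oplus N^*$. For $t\neq0$, the orbits in $\mu^{-1}(t\,d\chi)$ are free, hence closed, hence $\chi$-semistable. Together with Lemma \ref{l:rotate}, this shows that $G$ acts freely on $\cZ^\chi$. By Luna's slice theorem, $\cZ^\chi\to\cX:=\cZ^\chi/G$ is a principal bundle. Moreover, $\cX$ is projective over $\cZ\git G$.

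Identify $E$ with a product of groups of roots of unity, of orders $m_1,\dots,m_s$. It acts by rescaling the variables on the field
\[
L=\C((t_1))\cdots((t_s)),\qquad\text{with fixed field}\qquad F=\C((t_1^{m_1}))\cdots((t_s^{m_s})).
\]
Let $\mathcal O_F\subset\mathcal O_L$ be the rings of the lexicographic valuation. They are henselian, with residue field $\C$. We write ${}^ev$ for the Galois action of $e\in E$ on an $L$-point $v$, and $e\cdot v$ for its action through $G$.

Call a vector $v$ in a representation of $G$ over $L$ \emph{twisted} if ${}^ev=e\cdot v$ for all $e\in E$. By Galois descent, the twisted vectors are an $F$-form of the representation. In particular they are Zariski dense, so there is a twisted $x\in N(L)$ with finite stabilizer. The linear map
\[
N^*(L)\to\g^*(L),\qquad y\mapsto\mu(x,y),
\]
is then surjective, and it respects the $F$-forms. As $d\chi$ is twisted, we find a twisted $v=(x,y)$ with $\mu(v)=d\chi$. Multiplying by an element of $F^\times$ of large valuation, we obtain a twisted point $v\in\cZ^\chi(L)$ whose coordinates lie in $\mathcal O_L$.

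The image of $v$ in $\cX$ is Galois invariant, so it is an $F$-point. It lies over an $\mathcal O_F$-point of $\cZ\git G$, so by properness it extends to an $\mathcal O_F$-point of $\cX$. Since $\cZ^\chi\to\cX$ is smooth and surjective, this lifts to some $v'\in\cZ^\chi(\mathcal O_F)$. Write $v=g\cdot v'$ with $g\in G(L)$. By freeness,
\[
{}^eg=eg\qquad\text{for all }e\in E.
\]

Let $B$ be a Borel subgroup and let $b\in(G/B)(\C)$ be the specialization of $gB$. The group $E$ preserves the valuation and acts trivially on the residue field. So ${}^egB$ also specializes to $b$, while $egB$ specializes to $e\cdot b$. Hence $E$ fixes $b$. A finite subgroup of a Borel subgroup lies in a maximal torus.
\end{proof}

\subsection{Proof of Theorem \ref{t:special}}
By a theorem of Borel and Steinberg \cite{Bo,St}, all elementary abelian subgroups of $G$ lie in tori if and only if $G$ has no torsion primes. This means that $[G,G]$ is simply connected with all factors of type $A$ or $C$. So Proposition \ref{p:toral} gives the first assertion.

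The group $SL_n$ occurs in the usual presentation of the cotangent bundle of a Grassmannian. For the symplectic group, fix $m\ge1$ and let
\[
G=Sp_{2n}\times\prod_{j=1}^{2n-1}GL_j,\qquad N=(\C^{2n})^{\oplus m}\oplus\bigoplus_{j=1}^{2n-1}\Hom(\C^j,\C^{j+1}),\qquad\chi=\prod_j{\det}_{GL_j}.
\]
The case $m=1$ is the representation of \cite{BGM}. A general complete flag splits $\C^{2n}$ into $n$ orthogonal planes, each with a marked line. Its stabilizer in $Sp_{2n}$ is a product of Borel subgroups of $SL_2$, and this acts freely on a general vector. So a general point $x\in N$ has trivial stabilizer. Since $\mu(x,-)$ is then surjective, $\mu^{-1}(d\chi)$ is nonempty.

At any point of $\mu^{-1}(d\chi)$, the computation following \eqref{e:moment} shows that the maps $x_j$ are injective and that $A=x_{2n-1}y_{2n-1}$ has distinct eigenvalues. An element of the stabilizer is therefore determined by its component $h\in Sp_{2n}$. This component commutes with $A$, so it is semisimple.

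Suppose that $h\ne1$. Then $P=\mathrm{im}(h-1)$ is a nonzero $A$-stable symplectic subspace. The $m$ vectors and $m$ covectors are fixed by $h$, so they are annihilated by $\mf{sp}(P)$. The moment map equation then says that $A|_P$ is orthogonal to $\mf{sp}(P)$, that is, self-adjoint. The characteristic polynomial of a self-adjoint operator on a symplectic space is a square, which is a contradiction. \qed

\section{Reductions of the Springer resolution}\label{s:springer}

We return to the setting of Section \ref{ss:class}. Write $N=U^{\oplus a}$ and $Y=Y_a(G,U)$. Let $T\subset B$ be a maximal torus, of dimension $r$, so that $2\dim B=\dim G+r$. Let $\Psi$ be the set of nonzero weights of $U\oplus U^*$. It generates $X^*(T)$ because $U$ is faithful. We call $\Psi$ \emph{unimodular} if every basis of $X^*(T)_\Q$ contained in $\Psi$ generates $X^*(T)$.

Put $\cB=G/B$ and
\[
Z=T^*\cB\times_{\g^*}V=G\times_B\mu^{-1}(\mf b^\perp)\subset\cB\times V.
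\]
With the appropriate sign on $T^*\cB$, this is the zero fibre of the moment map of $T^*\cB\times V$. Choose a character $\chi$ of $T$ which defines an ample line bundle on $\cB$ and lies in no proper subspace spanned by elements of $\Psi$. The GIT quotient $X=Z^\chi\git G$ comes with a projective morphism $\pi\colon X\to Y$. We will show that $\pi$ is always a $\Q$-factorial terminalization, and that $X$ is smooth exactly when $\Psi$ is unimodular.

\subsection{Normality and irreducibility}

\begin{lem}\label{l:normal}
The variety $Y$ is normal and irreducible, $X$ is irreducible, and $\pi$ is birational. The dimension of $Y$ is $\dim V-2\dim B$.
\end{lem}

\begin{proof}
The map $\mu$ is smooth on the open set $V^\circ$ of points with finite stabilizer. Each nonzero $\xi\in\g$ has rank at least $2a$ on $V$. Letting $\xi$ range over $\mathbb P(\g)$ and using \eqref{e:a}, we get
\[
\codim(V\smallsetminus V^\circ)\ge2a-\dim G+1\ge r+3 .
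\]
The scheme $\mu^{-1}(\cN)$ is cut out by $r$ equations, and its intersection with $V^\circ$ is smooth over the normal variety $\cN$. So it is a complete intersection which is regular in codimension one. It is therefore normal, and irreducible because it is a cone. Both properties pass to $Y$.

Next consider $\mu^{-1}(\mf b^\perp)\to N$. Over the locus $N_k$ where the stabilizer in $B$ has dimension $k$, the fibres are vector spaces of dimension $\dim N-\dim B+k$. The set of pairs $(\xi,x)\in(\mf b\smallsetminus0)\times N$ with $\xi x=0$ has dimension at most $\dim B+\dim N-a<\dim N$. Hence $\codim N_k>k$ for $k>0$. Every component of $\mu^{-1}(\mf b^\perp)$ has dimension at least $2\dim N-\dim B$, so the only component is the closure of the vector bundle over $N_0$. Thus $Z$ is irreducible.

Let $V_\pr\subset V$ be the saturated open set of points with closed orbit and trivial stabilizer. Since $G\subset SL(U)$ and $a\geq\dim U$, it contains $(x,0)$ for every surjective $x\in N=\Hom(\C^a,U)$. So it defines a nonempty open set $Y_\pr\subset Y$, of dimension $\dim V-r-\dim G$. All points of $\cB\times V_\pr$ are stable by the Hilbert--Mumford criterion. Therefore
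\[
\pi^{-1}(Y_\pr)=(T^*\cB\times_{\g^*}V_\pr)/G .
\]
As $\mu$ is smooth on $V_\pr$ and $T^*\cB\to\cN$ is birational, $\pi$ is birational.
\end{proof}

\subsection{Codimension of fixed points}

\begin{prop}\label{p:terminal}
The variety $Y$ is a conical symplectic singularity, and $\pi$ is a $\Q$-factorial terminalization. The variety $X$ is smooth if and only if $\Psi$ is unimodular.
\end{prop}

\begin{proof}
The stabilizer of a point with closed orbit in $Z^\chi$ is reductive and fixes a point of $\cB$. So the orbit contains a point $(B,v)$ whose stabilizer $S$ lies in $T$. Then $S$ is the common kernel of the set $\Psi_v\subset\Psi$ of nonzero weights occurring in $v$. Semistability forces $\chi$ to be trivial on $S^\circ$, so $\chi$ lies in the span of $\Psi_v$. By the choice of $\chi$, the set $\Psi_v$ spans $X^*(T)_\Q$. Hence $S$ is finite, and it is trivial if $\Psi$ is unimodular.

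It follows that all orbits in $Z^\chi$ are closed, and that $X$ is a symplectic orbifold. Near the image of $(B,v)$ it is isomorphic to $W/S$, where $W$ is the symplectic slice. The tangent space to $T^*\cB$ is isomorphic to $\g/\mf t$ as an $S$-module. So in the representation ring of $S$ we have
\[
[W]=[V]+[\g/\mf t]-2[\g]=[V]-[\g]-[\mf t].
\]
For $1\ne s\in S$, the faithfulness of $U$ and \eqref{e:a} give
\begin{equation}\label{e:codim}
\codim W^s=\codim V^s-\codim\g^s\ge2a-(\dim G-r)\ge2r+2\ge4 .
\end{equation}
By the Chevalley--Shephard--Todd theorem, the singular locus of $X$ is the image of the non-free locus, and it has codimension at least four. So $X$ is terminal by \cite{Na1}. It is $\Q$-factorial since it has quotient singularities.

The canonical class of $X$ is trivial and $Y$ is normal, so $\pi$ is crepant. In particular it is an isomorphism over the smooth locus of $Y$, and $Y$ has symplectic singularities. Scaling $V$ contracts $Y$ to a point and gives the symplectic form weight two.

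It remains to find a nontrivial stabilizer when $\Psi$ is not unimodular. Choose independent $\lambda_1,\dots,\lambda_r\in\Psi$ generating a proper sublattice. After changing signs they are weights of $U$. Fix a Hermitian metric on $U$, invariant under a maximal compact subgroup compatible with $T$. Take unit vectors $u_i$ of weight $\lambda_i$, with Hermitian duals $u_i^*\in U^*$. Since $a\geq 2r$, we can form $v\in V$ by placing $u_i$ in the $i$-th copy of $U$ and $u_i^*$ in the $(r+i)$-th copy of $U^*$.

Then $\mu(v)=0$. The real moment maps of $u_i$ and $u_i^*$ cancel, so $Gv$ is closed \cite{KN} and $G_v$ is reductive. The torus $T$ normalizes $G_v$, so $T\cap G_v$ contains a maximal torus of $G_v$. But $T\cap G_v=\bigcap_i\ker\lambda_i$ is finite and nontrivial. Hence $G_v$ is finite, and $(B,v)$ is a stable point of $Z$ with nontrivial stabilizer.
\end{proof}

\subsection{Unimodular representations}

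\begin{prop}\label{p:unimodular}
The set $\Psi$ is unimodular if and only if $U$ is as in Theorem \ref{t:class}.
\end{prop}

\begin{proof}
Unimodularity says that, for every basis contained in $\Psi$, all elements of $\Psi$ have integer coordinates. This property passes to subsets, taken inside their span.

We first check the listed pairs. For $SO_n$ and $Sp_{2n}$, the set $\Psi$ is a basis up to sign. For $(SL_n,\C^n)$ and $(Spin_7,\C^8)$, it consists up to sign of $r+1$ vectors with sum zero. For $PGL_n$, $G_2$ and $PSp_6$, it is a root system of type $A_{n-1}$, $A_2$ and $A_3$ respectively. All of these are unimodular.

For $\Lambda^3\C^6$, let $\e_1,\dots,\e_6$ be the weights of $\C^6$. Then $\Psi$ consists of the vectors $\pm(f_i+f_j)$, $1\le i<j\le5$, where the $f_i=\e_i+\frac12\e_6$ are independent. A basis corresponds to a graph on five vertices in which every component has exactly one cycle, of odd length. There is room for only one component, so every basis has determinant $\pm2$ with respect to the $f_i$. By Cramer's rule $\Psi$ is unimodular. (It is the regular matroid $R_{10}$.)

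Conversely, assume that $\Psi$ is unimodular. Let $\lambda$ be a weight of $U$ and $\alpha$ a root with $k=\langle\lambda,\alpha^\vee\rangle\ge2$. Then $\lambda-\alpha$ and $\lambda-2\alpha$ are weights. If $\lambda$ and $\alpha$ are independent, then $\lambda-\alpha$ is half the sum of two independent elements of $\Psi$, which is impossible. Otherwise $\lambda-\alpha=(1-2/k)\lambda$, which forces $k=2$ and $\lambda=\alpha$. So $\Psi$ is a union of Weyl orbits of short roots and of minuscule weights.

The root system $D_4$ is not unimodular, since $\e_1+\e_3$ is half the sum of the four roots $\e_1\pm\e_2$, $\e_3\pm\e_4$. This excludes the short roots outside types $A_n$, $B_n$, $C_3$ and $G_2$.

For minuscule weights we use Heller's bound $|\Psi|\le r(r+1)$ for unimodular systems \cite{He}. It excludes $E_6$, the spin weights of $B_n$ for $n\ge5$, the half-spin weights of $D_n$ for $n=5$ and $n\ge7$, and $\Lambda^k\C^n$ for $3\le k\le n/2$ with $(k,n)\ne(3,6)$. Up to isomorphisms in low rank and triality, the remaining unlisted cases are the following.
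\begin{itemize}
\item $\Lambda^2\C^n$ with $n\ge5$. In the basis $\{\e_1+\e_j\}_{j\ge2}$, the coefficient of $\e_1+\e_4$ in $\e_2+\e_3$ is $-2/(n-2)$.
\item The spin weights of $B_4$. Choose a basis among the weights of one half-spin representation of $D_4$. The weights of the other have coordinates $\pm\frac12$.
\item The half-spin weights of $D_6$. The weights $w_0=\frac12(1,\dots,1)$ and $w_j=w_0-\e_1-\e_j$, $2\le j\le6$, are a basis, and
\[
w_0-\e_2-\e_3=\tfrac12(w_0+w_2+w_3-w_4-w_5-w_6).
\]
\item The minuscule weights of $E_7$. Those orthogonal to a given root form the half-spin weights of $D_6$.
\end{itemize}
None of these is unimodular.

Finally, $\Psi$ cannot contain two different listed systems. In type $A$ the roots alone attain Heller's bound. The other unions in types $A_3$, $A_5$, $B_2$, $B_3$, $C_3$ have $14$, $32$, $8$, $14$, $18$ elements, against bounds $12$, $30$, $6$, $12$, $12$. In type $D_4$, a union of two is equivalent under triality to the spin weights of $B_4$.
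\end{proof}

\subsection{Proof of Theorem \ref{t:class}}
Namikawa \cite{Na2} has shown that if a conical symplectic singularity has a projective symplectic resolution, then all of its $\Q$-factorial terminalizations are smooth. The theorem therefore follows from Lemma \ref{l:normal} and Propositions \ref{p:terminal} and \ref{p:unimodular}. \qed

\begin{remark}
Bounding fixed loci through a virtual tangent representation, as in \eqref{e:codim}, and then excluding resolutions by a singular terminalization is the method applied to character varieties by Bellamy and Schedler \cite{BS2}.
\end{remark}

\section{The group $G_2$}\label{s:g2}

Let $G=G_2$, $a\ge9$ and $Y=Y_a(G_2,\C^7)$. Then $V\cong\C^7\otimes\C^{2a}$, so $Sp_{2a}$ acts on $Y$. Fix $v\in V_\pr\cap\mu^{-1}(0)$, with image $y_0\in Y$. By the slice theorem, $V$ is isomorphic near $Gv$ to $T^*G\times W$, for a symplectic vector space $W$. This gives an isomorphism of analytic Poisson germs
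\begin{equation}\label{e:germ}
(Y,y_0)\cong(\cN\times W,0).
\end{equation}
We distinguish $Y$ from the known families using two invariants.

\subsection{Isotropy Lie algebras}
For a point of a Poisson variety with maximal ideal $\mf m$, the \emph{isotropy Lie algebra} is
\[
\{f\in\mf m:\{f,\mf m\}\subset\mf m\}/\mf m^2 .
\]
It depends only on the germ, is additive for products, and vanishes on symplectic manifolds. By \eqref{e:germ}, the isotropy Lie algebra of $Y$ at $y_0$ is $\g_2$.

\begin{lem}\label{l:classical}
Every simple quotient of an isotropy Lie algebra of a linear reduction is of classical type.
\end{lem}

\begin{proof}
By the slice theorem we may work at the origin of $(\mu_{W'}^{-1}(0)\git S)_{\mathrm{red}}$. Splitting off a symplectic vector space, we may assume that $(W')^S=0$. Then $\mf m$ is graded in degrees at least two, and the bracket has degree $-2$. So the isotropy Lie algebra is $\mf m/\mf m^2$, and its part of degree greater than two is a nilpotent ideal. The part of degree two is a quotient of $\mf{sp}(W')^S$. By Schur's lemma, this is a sum of general linear, orthogonal and symplectic Lie algebras.
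\end{proof}

\begin{lem}\label{l:product}
The Poisson variety $Y$ is not a product of two Poisson varieties of positive dimension.
\end{lem}

\begin{proof}
By Schwarz's theorem \cite{Sch}, $\C[V]^{G_2}$ is generated by one copy each of $S^2\C^{2a}$, $\Lambda^3\C^{2a}$ and $\Lambda^4\C^{2a}$, in degrees two, three and four. The variety $Y$ is cut out of $V\git G_2$ by equations of degrees four and twelve. So the isotropy Lie algebra at the vertex is $\mf l=\mf m/\mf m^2$, and it is the semidirect product of $\mf{sp}_{2a}$ with a nilpotent ideal. Of the three spaces of generators, only the last has nonzero $Sp_{2a}$-invariants, and these form a line. Hence the centralizer of $\mf{sp}_{2a}$ in $\mf l$ has dimension at most one.

Suppose that $Y=Y_1\times Y_2$. Then $\mf l=\mf l_1\oplus\mf l_2$, where $\mf l_i$ is a Zariski cotangent space of $Y_i$. The quotient of $\mf l$ by its radical is simple, so we may assume that $\mf l_2$ is solvable. Then $\mf{sp}_{2a}\subset\mf l_1$, and $\mf l_2$ centralizes it. Thus $\dim Y_2\le\dim\mf l_2\le1$. Since $Y_2$ is generically symplectic, it is a point.
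\end{proof}

\subsection{Monodromy in codimension two}
Let $Y'$ be a variety with a symplectic resolution. Let $\Sigma$ be a connected component of the set of points at which $Y'$ is analytically the product of a Kleinian singularity with a smooth germ. Near $\Sigma$, every symplectic resolution is locally the product of the minimal resolution with that germ; see \cite{Na3}. So $\pi_1(\Sigma)$ permutes the components of an exceptional fibre, and the resulting \emph{monodromy group} depends only on $Y'$ and $\Sigma$.

Along the subregular orbit, the nilpotent cone of $G_2$ has a singularity of type $D_4$ with monodromy group $S_3$ \cite{Sl}. Since the orbit is conical, the whole monodromy is realized in any neighborhood of the origin. By \eqref{e:germ}, $Y$ has a component $\Sigma$ of type $D_4$ with monodromy group $S_3$.

\begin{lem}\label{l:monodromy}
All monodromy groups of a Slodowy cone of classical type are $2$-groups.
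\end{lem}

\begin{proof}
We may take $H$ to be a product of groups $GL_n$, $SO_n$ and $Sp_{2n}$. The component groups of the centralizers of nilpotent elements are then $2$-groups \cite{CM}. The affinization $\widetilde Y$ of $T^*(H/P)$ is finite over a nilpotent orbit closure. So it has finitely many $H$-orbits, and its stabilizers have finite index in such centralizers. Their component groups are again $2$-groups. Over an orbit $H/H_y\subset\widetilde Y$, the components of the fibres of $T^*(H/P)\to\widetilde Y$ are permuted through $\pi_0(H_y)$.

Let $\mathcal S$ be a Slodowy slice. Since $H\times\mathcal S\to\mf h$ is smooth, the Slodowy cone is a connected component of $\widetilde Y\times_{\mf h}\mathcal S$, and it is resolved by the pullback of $T^*(H/P)$. Each $\Sigma$ is smooth and irreducible, so a dense Zariski open subset $\Sigma'$ lies in a single orbit. The lemma follows because $\pi_1(\Sigma')\to\pi_1(\Sigma)$ is surjective.
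\end{proof}

\subsection{Proof of Theorem \ref{t:new}}
The dimension and the existence of a resolution are given by Theorem \ref{t:class}. Part (a) is Lemma \ref{l:product}. Part (b) follows from Lemma \ref{l:classical}, since $\g_2$ is an isotropy Lie algebra of $Y$. All singularities of affine Grassmannian slices in codimension two are of type $A$ \cite{MOV}, whereas $Y$ has one of type $D_4$. This proves (c).

For (d), Lemma \ref{l:monodromy} excludes the classical types. A Slodowy cone is a product over the simple factors of $H$, so by (a) it remains to consider $H$ simple of exceptional type. Such a cone has dimension at most $240$, while $\dim Y=14a-16\ge250$ for $a\ge19$. \qed

\end{document}
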